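\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\QZ}{\mathbb Q/\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Integral class field theory for regular local rings}
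\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the reciprocity map of an excellent henselian regular local ring with finite residue field is injective, in every dimension and in equal or mixed characteristic. The main point is that the degree zero part of each id\`ele class group with modulus has finite exponent. We also prove the existence theorem, including its $p$-primary part for complete rings. This refines Sato's $\ell$-adic class field theory to an integral one.
\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be an excellent henselian regular local ring of dimension $n\ge1$ whose residue field $k$ is finite of characteristic $p$. We allow $A$ to be of mixed characteristic and ramified. Write $X=\Spec A$, $K=\Frac A$, and $s$ for the closed point. For an effective divisor $D$ with complement $U$, put
\[ C_D:=H^n_s(X_\Nis,\cK^M_n(\cO_X,\mathcal I_D)),\qquad C_U:=\varprojlim_N C_{ND}. \]
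There are a surjective degree map $C_D\to\Z$ (Corollary \ref{cor:unr}) and a reciprocity map $\rho_U:C_U\to\pi_1^\ab(U)$ (\S\ref{sec3}). For $A\supset\mathbb F_p$ and $\ell\ne p$, Sato \cite{Sato} identified $C_D/\ell^r$ with an \'etale cohomology group, assuming a part of the Bloch--Kato conjecture which is now a theorem. Results with finite coefficients cannot detect divisible elements in the kernel of $\rho_U$. Our main result shows that there are none.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item The kernel $C_D^0$ of the degree map has finite exponent, and it is finite if $D$ is reduced. Its prime-to-$p$ part is isomorphic to $\bigoplus_y k_y^\times$, where $y$ runs through the components of $D$ and $k_y$ is the residue field of the normalization of $A/y$.
\item The map $\rho_U:C_U\to\pi_1^\ab(U)$ is injective and has dense image.
\item If $A$ is complete or $m$ is prime to $p$, then $\rho_U$ induces an isomorphism
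\[ H^1(U,\Z/m)\simeq\varinjlim_N\Hom(C_{ND},\Z/m). \]
\end{enumerate}
\end{thm}

The key to (1) is an analogue of Moore's uniqueness of reciprocity laws for arbitrary, possibly singular, excellent henselian local domains with finite residue field (Proposition \ref{prop:moore}). We apply it to the components of $D$. For (3) we attach to a character of $C_D$ a polar part along each divisor and show that these glue in codimension two (\S\ref{sec5}). The purity theorem of \v Cesnavi\v cius and Scholze \cite{CS} then glues them on $X$. Thus we need neither a Gersten resolution nor a $p$-adic duality theorem. Assertion (2) follows from (1), (3) and approximation.

We turn to the class field theory of $K$. Put $C_K:=\varprojlim_DC_D$, each $C_D$ being discrete, and let $j:U\to X$ be the inclusion.

\begin{cor}\label{cor:main}
\begin{enumerate}
\item The map $\rho_K:C_K\to\Gal(K^\ab/K)$ is injective with dense image. If $A$ is complete, it induces a bijection between finite abelian extensions of $K$ and open subgroups of finite index in $C_K$.
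\item For $\ell\ne p$, the localized Chern class maps of \cite[\S3]{Sato} are bijective, and they induce an isomorphism
\[ C_D\otimes\Z_\ell\simeq\varprojlim_rH^{2n}_s(X_{\text{\rm\'et}},j_!\mu_{\ell^r}^{\otimes n}). \]
\end{enumerate}
\end{cor}

\noindent The first part is the limit of the theorem over $D$. For the second, Gabber's duality theorem \cite[XVII]{ILO} makes the $r$-th group on the right dual to $H^1(U,\Z/\ell^r)$. The resulting pairing with $C_D$ is that of \S\ref{sec3} up to sign, since both are computed by cup products and residues. As $C_{ND}/\ell^r$ is independent of $N\ge1$, parts (3) and (1) of the theorem give the assertion.

Part (3) is due to Saito \cite{Saito} for $n=2$; see Suzuki \cite{Suzuki} for perfect residue fields. In characteristic $p$, the closest results are those of Matsumi \cite{M1} for $n=3$, of Sato for the $\ell$-part, and of Kerz and Zhao \cite{KZ} for the $p$-part. Sato also reports a $p$-adic result of Matsumi in any dimension. A duality for semistable rings of mixed characteristic is sketched in \cite{M3}. The possibility of a divisible kernel is left open in \cite{Sato} and raised in \cite{M2}. Parts (1) and (2) are local counterparts of the finiteness and injectivity theorems of Kato and Saito \cite{KS} for arithmetic schemes. We borrow the description of characters by flags from \cite{KS}, and the use of coherent duality on leading terms from \cite{Saito,M1}. Moving one-cycles into transversal position is familiar from \cite{SS,GLL}.

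Regularity cannot be dropped from (2), by the normal surface singularities with completely split coverings studied in \cite{Saito}. Completeness cannot be dropped from (3). Indeed, for the henselization of $\mathbb F_p[t_1,t_2]$ at the origin and $D=\operatorname{div}(t_1)$, the group $H^1(U,\Z/p)$ is countable. The Artin--Schreier classes of the elements $c/t_1$ $(c\in A)$ show that $C_{2D}/p$ is infinite, so its dual is uncountable.

\section*{Notation}
We write $K_q$ and $\cK_q$ for Milnor $K$-groups and their Nisnevich sheaves. The stalks of $\cK_q(\cO,\mathcal J)=\ker(\cK_q(\cO)\to\cK_q(\cO/\mathcal J))$ are generated by symbols of units with first entry in $1+\mathcal J$ \cite[\S1.3]{KS}. A \emph{character} is a homomorphism to $\QZ$, and we regard $\Z/m$ as a subgroup of $\QZ$. For a point $x$ of a normal scheme with function field $K$, the fraction fields of the henselization and the strict henselization at $x$ are $K_x$ and $K_x^\sh$. The set of points of codimension $a$ of $X$ is $X^a$. Signs depending only on degrees are suppressed.

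For a field $F$, let $\mu(F)$ be its group of roots of unity and put $H^q(F):=H^q(F,\QZ(q-1))$, with logarithmic de Rham--Witt coefficients at the characteristic. A $0$-local field is a finite field. A $d$-local field is an excellent henselian discrete valuation field with $(d-1)$-local residue field. We use the following facts.
\begin{enumerate}
\item[(F1)] $K_q(F)/m\simeq H^q(F,\Z/m(q))$ for all $q$ and $m$ \cite{V,BK}.
\item[(F2)] For a $d$-local field $L$, iterated residues give $\inv:H^{d+1}(L)\simeq\QZ$, compatible with corestriction. Norms are surjective on $K_{d+1}/m$. For $d\ge1$, a class $\psi\in H^1(L)$ is unramified if and only if $\inv(\psi\cup-)$ kills the symbols of units in $K_d(L)$. See \cite{K1} and \cite[\S3]{KS}.
\item[(F3)] On the excellent schemes considered here, the residue maps for $K_*$ and for $H^*$ form complexes, covariant for proper morphisms \cite{K3,K2}. We refer to this as \emph{reciprocity}.
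\end{enumerate}

\section{Preliminaries on henselian discrete valuation fields}\label{sec2}
Let $L$ be a henselian discrete valuation field with valuation $v$, ring $O$, prime element $t$ and residue field $F$. The kernel $U^0$ of the residue map on $K_q(L)$ is generated by symbols of units. For $i\ge1$, let $U^i$ be generated by the symbols with first entry in $1+t^iO$. Then $U^0/U^1=K_q(F)$. Put $W:=\Omega^1_F\oplus F\dlog t$, and let $d_i:=d+i\dlog t\wedge$ act on $\Lambda^*W$. We abbreviate $b_2,\dots,b_q$ to $b$ in symbols and forms. There are surjections
\[ \sigma_i:\Lambda^{q-1}W\to U^i/U^{i+1},\qquad \bar a\dlog b\mapsto\{1+at^i,b\} \]
(\cite[\S1.3]{K1}, \cite[\S4]{BK}). The Steinberg relation gives $\sigma_id_i=0$ and the Dennis--Stein identity
\begin{equation}\label{eq:DS}
\{1-xy,x\}=\Big\{\frac{1-xy}{1-y},\,-\frac{1-x}{1-y}\Big\}.
\end{equation}

For the rest of this section assume $\ch F=p$ and $[F:F^p]=p^{n-1}$, with $n\ge2$. Let $L_1/L$ be an unramified algebraic extension whose residue field $F_1$ is $(n-1)$-local. Denote by $\res$ the composite
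\[ \Lambda^nW\otimes F_1=\Omega^{n-1}_{F_1}\to H^n(F_1)\xrightarrow{\inv}\QZ. \]
It is non-zero, kills exact forms, and is invariant under the Cartier operator $C$. A character $\chi$ of $K_n(L_1)/p$ has \emph{leading term} $(i,\rho)$, with $i\ge1$ and $\rho\in W$, if it kills $U^{i+1}$ and $\chi(\sigma_i\omega)=\res(\rho\wedge\omega)$ for all $\omega$. We apply this term to $\psi\in H^1(L,\Z/p)$ through $\inv(\psi\cup-)$.

Put $e:=pv(p)/(p-1)\le\infty$. If $\ch L=p$, let $\langle x\rangle$ be the Artin--Schreier class of $x$. If $\ch L=0$, let $\zeta$ be a primitive $p$-th root of unity and $\lambda:=\zeta-1$; when $\zeta\in L$, let $\langle x\rangle$ be the Kummer class of $1+\lambda^px$. We have $U^i\subset pK_q(L)$ for $i>e$. Moreover \cite[\S\S4,5]{BK}, for $v(x),v(y)>0$ and $a\in O$,
\begin{equation}\label{eq:BK}
\begin{gathered}
\{1+x,1+y\}\equiv-\{1+xy,-x\}\bmod U^{v(xy)+1},\\
\inv(\langle a\rangle\cup\{b_1,\dots,b_n\})=\res(\bar a\dlog b_1\wedge\dots\wedge\dlog b_n).
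\end{gathered}
\end{equation}
This gives the usual formulas for refined Swan conductors \cite{K4}, up to a factor in $\mathbb F_p^\times$ which plays no role:
\begin{enumerate}
\item[(a)] for $1\le i<e$ and $c\in O$, the class $\langle ct^{-i}\rangle$ has leading term $(i,d_{-i}\bar c)$;
\item[(b)] if $\ch L=0$ and $\zeta\in L$, the Kummer class of $u\in L^\times$ has leading term $(e,t^e\lambda^{-p}\dlog u)$.
\end{enumerate}
When $\ch L=p$ or $\zeta\in L$, every ramified class of order $p$ has a representative of type (a) or (b) with $\rho\ne0$.

\begin{lem}\label{lem:realize}
If a character of $K_n(L_1)/p$ has leading term $(i,\rho)$, then some $\psi\in H^1(L,\Z/p)$ has leading term $(i,\rho)$ for every choice of $L_1$.
\end{lem}
\begin{proof}
We may assume $\rho\ne0$, so $i\le e$. Since $\sigma_id_i=0$ and $\res$ kills exact forms, $d_{-i}\rho=0$. If $p\nmid i$, this gives $\rho=d_{-i}\bar c$. If $p\mid i$ and $i<e$, then $(1+at^{i/p})^p\equiv1+a^pt^i$ shows that $\res(a^p\rho\wedge\dlog b)=0$ for all $a,b$. Hence $C\rho=0$, and again $\rho=d_{-i}\bar c$. If $i=e$ and $\zeta\in L$, then $(1+\lambda a)^p\equiv1+\lambda^p(a^p-a)$ shows that $C$ fixes $\lambda^pt^{-e}\rho$, so this form is $\dlog u$. Now use (a) and (b).

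If $\ch L=0$ and $\zeta\notin L$, form the class over $L(\zeta)$, take its corestriction and divide by $[L(\zeta):L]$. For $i<e$ the computation of (a) applies unchanged. For $i=e$ the extension is unramified, and we apply the previous case to the character composed with the norm.
\end{proof}

\begin{lem}\label{lem:brauer}
Assume $\ch L=0$ and $\zeta\in L$. If $\beta\in\Br(L)[p]=K_2(L)/p$ satisfies $\inv(\beta\cup K_{n-1}(L_1))=0$, then $\beta$ is split by a finite unramified extension.
\end{lem}
\begin{proof}
Pairing with $\{1+a\lambda^p,b_3,\dots,b_n\}$ gives $\dlog\beta=0$ in $\Lambda^2W$, so $\beta\in U^1$ by (F1). Suppose $\beta\equiv\sigma_i(\omega)$ with $1\le i<e$. Pairing with $\{1+a\lambda^pt^{-i},b_3,\dots,b_n\}$ gives $d_i\omega=0$ by \eqref{eq:BK}. Thus $\omega$ is $d_i$-exact, modulo forms $a^p\dlog b$ when $p\mid i$. Hence $\beta\in U^{i+1}$ modulo $p$. We arrive at $\beta\in U^e$, and $p$-th roots of elements $1+a\lambda^p$ generate unramified extensions.
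\end{proof}

\section{Reciprocity maps}\label{sec3}
Let $B$ be an excellent henselian local domain of dimension $d$ with finite residue field of characteristic $p$. Put $F=\Frac B$ and $Y=\Spec B$, with closed point $s$.

A \emph{chain} $\delta$ of length $i$ is a sequence $B=B_0,\dots,B_i=B_\delta$ in which $B_{j+1}$ is the henselization of $B_j$ at a prime $\mathfrak p$ with $\dim B_j/\mathfrak p=1$. It \emph{ends at} the image in $Y$ of the closed point of $B_\delta$. A \emph{flag} $P$ is a chain of length $d$; its ring is a $d$-local field $F_P$. Chains ending at $x$ correspond to flags of $\overline{\{x\}}$. A \emph{gap} $Q$ is defined like a flag, except that exactly one step has $\dim B_j/\mathfrak p=2$. If $Q$ is a gap or a chain of length $d-1$, we write $P\succ Q$ for the flags obtained by inserting the missing step.

Iterating the presentation of top local cohomology in \cite[Lemma 3.1]{Sato} gives the following description of Kato and Saito \cite[\S1.6]{KS}. For a Nisnevich sheaf $\cF$, a character of $H^d_s(Y_\Nis,\cF)$ is the same as a collection of characters $\chi_P$ of $\cF(F_P)$ such that, for every $Q$ as above,
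\begin{equation}\label{eq:R}
\sum_{P\succ Q}\chi_P(a)=0\qquad(a\in\cF(B_Q)),\tag{R}
\end{equation}
the sum having finitely many non-zero terms.

A \emph{family of weight $q$} over $B$ is a collection of characters of the groups $K_q(F_P)$ satisfying \eqref{eq:R} for $\cK_q(\cO_Y,\mathcal J)$ with some $\mathcal J\ne0$. Thus the families of weight $n$ over $A$ are the characters of the groups $C_D$. Flags and gaps are unchanged by normalization. A flag \emph{passes through} a height one prime $w$ of the normalization if the valuation of $F_P$ restricts to $w$. We say that $\chi$ \emph{kills $U^i$ at $w$} if $\chi_P(U^i)=0$ for all such $P$. For $i=0$ we call $\chi$ \emph{unramified} at $w$.

\begin{lem}\label{lem:cont}
A collection satisfying \eqref{eq:R} for all gaps is a family if and only if it is unramified at almost all $w$ and kills some $U^N$ at each $w$. For families of a given weight, $N$ depends only on $\mathcal J$ and $w$. If $B$ is normal and $\mathcal J$ has valuation $1$ at $w$, then $N=1$ works.
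\end{lem}
\begin{proof}
Sufficiency is clear. Conversely, $\chi$ is unramified where $B$ is normal and $\mathcal J$ is trivial. Let $Q$ be a chain of length $d-1$ and $P\succ Q$. Choose a non-zero non-unit $g\in B$ which multiplies the normalization of $B$ into $\mathcal J$. The group $F_P^\times$ is generated by the elements $x$ of valuation $v(g)$ or $v(g)+1$. Extend such an $x$ by $g$ on the other branches of $B_Q$. Extend an element $\epsilon\in F_P$ of large valuation by zero. Then \eqref{eq:DS} rewrites $\{1-\epsilon,x\}$ as $\{1-\epsilon',u\}$, where $u\in B_Q^\times$, $v(\epsilon')\ge v(\epsilon)-v(g)-1$, and $\epsilon'=0$ on the other branches. Treating each entry in turn, we see that $U^NK_q(F_P)$, extended by zero, comes from $K_q(B_Q,\mathcal J)$ for $N=q(v(g)+1)$. The last assertion follows from \eqref{eq:DS} with $x=t$ and from $\{1-ut,t\}=-\{1-ut,u\}$.
\end{proof}

For $\psi\in H^1(F)$ put $\Psi(\psi)_P(a):=\inv(\psi\cup a)$. By (F2), (F3) and the existence of conductors, $\Psi(\psi)$ is a family of weight $d$, unramified exactly where $\psi$ is. Dualizing $\Psi$ for $B=A$ defines $\rho_U$.

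Let $F'/F$ be finite, and let $\chi$ be killed by an integer $m$ invertible in $F$. Then $\chi\circ N$ is a family over the normalization in $F'$. Indeed, norms preserve $U^0$, and $U^N\subset mK_q$ for large $N$.

\begin{lem}\label{lem:restrict}
Let $B$ be normal with $d\ge2$, let $\chi$ be a family of weight $q$, and let $t\in B$ be a prime element at $w\in Y^1$.
\begin{enumerate}
\item If $\chi$ kills $U^1$ at $w$, then $a\mapsto\chi_P(\tilde a)$ and $a\mapsto\chi_P(\{\tilde a,t\})$, where $\tilde a\in U^0$ lifts $a$, are families $\chi^w_0$ and $\chi^w_1$ over $B/w$, of weights $q$ and $q-1$.
\item If $\chi$ kills $U^{i+1}$ at $w$, with $i\ge1$, then there is $g\in B-w$ such that the $\chi_P\circ\sigma_i$ satisfy \eqref{eq:R} for the quasi-coherent sheaf on $\Spec B/w$ generated by the forms $g\dlog b$ with $b_j\in B^\times\cup\{t\}$.
\item If $\ch\kappa(w)=0$ and $q\ge d$, then $\chi$ kills $U^1$ at $w$.
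\item If $\chi$ vanishes on the flags through almost all $w$, or on all flags whose one-dimensional point lies in a given dense open set, then $\chi=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1), (2). Gaps of $B/w$ lift to gaps of $B$. Choose $g\in B-w$ vanishing to high order at all other primes where $\chi$ is ramified or $t$ vanishes. Let $Q$ be a chain of length $d-2$ of $B/w$, and view it as a chain of $B$. Lift the symbols in question to the two-dimensional ring $B_Q$, with first entry in $1+gB_Q$. In the relation for the gap $(Q,\text{generic point})$, only primes over $w$ contribute. This is \eqref{eq:R} for $Q$.

(3) Suppose $\chi$ kills $U^{i+1}$ with $i\ge1$. As $\sigma_id_i=0$ and $i$ is invertible, $\sigma_i$ is surjective already on $\Omega^{q-1}$. By (2) and local duality, $\chi\circ\sigma_i$ is given by a $B'$-linear map from $\Omega^{q-1}_{B'}$ to the canonical module of $\widehat{B'}$, where $B'=B/w$. That module is finite and torsion free. The map therefore factors through $\Lambda^{q-1}$ of the completed module of differentials, which has rank $d-2$. So it is zero, and we descend on $i$.

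(4) For the first assertion, use \eqref{eq:R} for gaps omitting the height one prime. By weak approximation, a symbol can be prescribed modulo $U^N$ at finitely many primes. The second assertion follows from the first by induction on $d$, using $\chi^w_1$.
\end{proof}

\begin{lem}\label{lem:dual}
Let $B$ be complete of characteristic $p$. A collection of characters $\phi_P$ of the additive groups $F_P$ satisfying \eqref{eq:R} for some $g\cO_Y\ne0$ has the form $\phi_P(a)=\res_P(a\omega)$ with $\omega\in\Omega^d_F$.
\end{lem}
\begin{proof}
By local duality, these collections form a one-dimensional $F$-vector space. It contains the non-zero collection given by $\omega=dx_1\wedge\dots\wedge dx_d$, where $x_j\in B$ form a $p$-basis of $F$. Indeed, regular top forms at a discrete valuation have trivial class in $H^{d+1}$ of the henselization.
\end{proof}

\begin{lem}\label{lem:blow}
Let $R$ be a two-dimensional excellent henselian normal local domain, $L=\Frac R$, and $\cY\to\Spec R$ a resolution. Let $m$ be invertible in $L$. Suppose given characters $\chi_y$ of $K_q(L_y)/m$ for all height one primes $y$, almost all unramified, whose sum vanishes on $K_q(L)$. They extend uniquely to characters $\chi_{x,C}$ of $K_q(L_{x,C})/m$, indexed by the closed points $x\in\cY$ and the branches $C$ of curves at $x$, such that $\sum_C\chi_{x,C}=0$ on $K_q(L_x)$. Moreover $\sum_x\chi_{x,C}=0$ on $K_q(L_C)$ for each exceptional curve $C$. These extensions are compatible with further blow-ups.
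\end{lem}
\begin{proof}
Let $z$ be the closed point and $E$ the closed fibre. Let $\cF$ be the extension by zero of $\mu_m^{\otimes q}$ from a dense open set, not containing $z$, on which $m$ is invertible and the $\chi_y$ are unramified. By (F1), $H^{q+1}_y(\cF)$ is $K_q(L_y)/m$ outside this set, and its quotient by $U^0$ inside. Localization on the punctured spectrum and proper base change give
\[ \Coker\Big(K_q(L)\to\bigoplus_yH^{q+1}_y(\cF)\Big)\hookrightarrow H^{q+2}_z(R,\cF)=H^{q+2}_E(\cY,\cF). \]
Extend $\sum\chi_y$ to the last group and pull it back along
$K_q(L_{x,C})\to H^{q+2}_x(\cY,\cF)\to H^{q+2}_E(\cY,\cF)$.
Both relations come from the Cousin complex of $\cY$. Uniqueness follows from weak approximation in $L_x$ at the exceptional branches.
\end{proof}

\section{Key results on Milnor $K$-groups}\label{sec4}
Let $R$ be an excellent henselian normal local domain of dimension $a\ge2$ with arbitrary residue field $\kappa$. Put
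\[ G_q(R):=\Coker\Big(\bigoplus_{\dim S=2}K_{q+2}(\kappa(S))\to\bigoplus_{\dim C=1}K_{q+1}(\kappa(C))\Big). \]
Let $\cY$ be a regular projective $R$-scheme, isomorphic to $\Spec R$ outside the closed point. Assume that its reduced closed fibre $E$ is a simple normal crossing divisor whose components $E_j$ are smooth over finite extensions $\kappa_j$ of $\kappa$. Fix a dense open subset $E^\circ$ of the regular locus of $E$. A curve is \emph{good} if on $\cY$ it meets $E$ transversally at a point of some $E^\circ\cap E_j$ which is separable over $\kappa_j$.

\begin{lem}\label{lem:move}
If $\kappa$ is infinite, $G_q(R)$ is generated by norms, from finite \'etale local $R$-algebras, of classes supported on good curves.
\end{lem}
\begin{proof}
Consider a class $(C,\alpha)$. We use induction on the number $r$ of point blow-ups of $\cY$ needed to make $C$ regular, for all \'etale extensions of $R$ at once.

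Let $r=0$. Let $x$ be the closed point of $C\subset\cY$, and $E_1$ a component through $x$. We may assume $\alpha=\{\pi,u_1,\dots,u_q\}$ with a prime element $\pi$ and units $u_i$. Choose sections $s_0,\dots,s_{a-1},v_0,\dots,v_q$ of a sufficiently ample line bundle $\mathcal L$ as follows. The section $s_0$ does not vanish at $x$. The sections $s_1,\dots,s_{a-1}$ generate the ideal of $C$ at $x$. The functions $v_0/s_0$ and $v_i/s_0$ restrict to $\pi$ and $u_i$. If $C$ is transversal to $E_1$, we take $v_0$ in $\mathcal L(-E_1)$ and form its zero scheme as a section of that bundle. Otherwise we take $s_{a-1}/s_0$ congruent modulo $\m_x^2$ to an equation of $E_1$.

These conditions concern only the restrictions modulo $\mathcal I_C^2$, and the sections divisible by $\mathcal I_C^2$ embed $\cY-C$. By Bertini's theorem we can therefore arrange that, for each $\sigma\in\{s_0,s_{a-1},v_0,\dots,v_q\}$, the scheme $V(s_1,\dots,s_{a-2},\sigma)\cap(E-x)$ lies in $E^\circ$ and is finite \'etale over the $\kappa_j$. On the component of $V(s_1,\dots,s_{a-2})$ through $x$, take the symbol $\{s_{a-1}/s_0,v_0/s_0,\dots,v_q/s_0\}$. Its boundary outside $E$ consists of $\pm(C,\alpha)$ and classes on good curves. In the non-transversal case there is one more class, on the branch of $v_0=0$ at $x$. That curve is regular and transversal to $E_1$, so the first case applies to it.

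For $r>0$, apply the case $r=0$ to the last scheme of the tower $\cY_r\to\dots\to\cY_0=\cY$, with a small enough $E^\circ$. Each resulting curve $C'$ is either good on $\cY$, or meets the exceptional divisor over a centre $x_j\in\cY_j$, $j<r$, transversally at a point $x'$ separable over $x_j$. In the latter case let $R'/R$ correspond to the separable closure $\kappa'$ of $\kappa$ in $\kappa(x')$. Then $C'$ lifts birationally to a curve over $R'$. Since $\kappa(x')=\kappa'\kappa(x_j)$, and the maximal ideal of $x_j$ generates that of $C'$, the lift is regular already on $\cY_j\otimes R'$. The induction hypothesis applies to it.
\end{proof}

\begin{prop}\label{prop:gersten}
If $R$ is regular, the residue map $G_q(R)\to K_q(\kappa)$ is bijective.
\end{prop}
\begin{proof}
If $\kappa$ is finite, pass to its $\Z_\ell$-extensions for two primes $\ell$ and use norms. So let $\kappa$ be infinite. A regular curve $C$ is a divisor $t=0$ on a regular surface, and the symbols $\{t,u_0,\dots,u_q\}$ show that symbols of units on $C$ vanish in $G_q(R)$. Thus $C$ defines a section $\iota_C:K_q(\kappa)\to G_q(R)$ of the residue map. Two regular curves with different tangents are the axes of a regular surface, and the symbols $\{t_1,t_2,u_1,\dots,u_q\}$ show that they define the same section. Hence $\iota=\iota_C$ is independent of $C$. It commutes with \'etale norms, as one sees by base change of $C$. Apply Lemma \ref{lem:move} to the blow-up of the closed point. Good curves lift to regular curves after an \'etale extension, so $\iota$ is surjective.
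\end{proof}

Induction on the codimension, using \cite[Lemma 3.1]{Sato}, gives the following. In the smooth case it is due to Kato \cite{K3}.

\begin{cor}\label{cor:unr}
For $x\in X^a$, the residue map $H^a_x(X_\Nis,\cK_n(\cO_X))\to K_{n-a}(\kappa(x))$ is bijective. In particular $C_0=\Z$, and the degree map $C_D\to C_0$ is surjective.\qed
\end{cor}

We return to $B$ as in \S\ref{sec3}, with $d\ge1$. The group $\mu(F)$ is finite. If $F$ contains a primitive $m$-th root of unity, then (F1) and (F2) give surjective Hilbert symbols $h_P:K_{d+1}(F_P)\to\mu_m$.

\begin{prop}\label{prop:moore}
Every family $\chi$ of weight $d+1$ over $B$ has finite order $m$, the field $F$ contains a primitive $m$-th root of unity, and $\chi_P=\theta\circ h_P$ for a single character $\theta$ of $\mu_m$.
\end{prop}
\begin{proof}
We may assume $B$ normal, and we use induction on $d$. For $d=1$ the group $K_2(F)/U^N$ is finite, and the assertion is local duality for the local field $F$. For $d\ge2$ it suffices to prove:
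\begin{enumerate}
\item[(i)] $\chi$ has finite order;
\item[(ii)] if $m\chi=0$ and $F$ contains a primitive $m$-th root of unity, then $\chi_P=\theta\circ h_P$ with $\theta$ independent of $P$.
\end{enumerate}
Indeed, the order $m$ is prime to $\ch F$, because $K_{d+1}(F_P)/p=0$ in characteristic $p$. Apply (ii) to $\chi\circ N$ over $F(\mu_m)$. The resulting $\theta$ is injective by (F2), and it is Galois invariant. So $\mu_m\subset F$.

\smallskip\noindent\textbf{Step 1: (ii) for $d=2$.} Given two height one primes, choose a resolution on which they and the closed fibre $E$ form a simple normal crossing divisor. Extend $\chi$ by Lemma \ref{lem:blow}. Identifying $K_3/m$ with the $m$-torsion of $H^3$, write $\chi_{x,C}=c_{x,C}\inv$. At a crossing with equations $t,t'$, the class $\xi\cup\{t,t'\}$, with $\xi$ unramified of order $m$, shows that the two constants agree. For a component $C$ of $E$, the description of $\Br(\kappa(C))$ by local invariants shows that $c_{x,C}$ is independent of $x$. As $E$ is connected, (ii) follows. (This step is part of the Hasse principle of \cite{Saito}.)

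\smallskip\noindent\textbf{Step 2: (i) for $d=2$.} After multiplication by a power of $p$, the family kills $U^1$ at every $y$, by Lemma \ref{lem:restrict}(3). Then $\chi^y_0=0$, since $K_3(\kappa(y))/U^N=0$ for all $N$. Hence $\chi$ is a character of $G_1(B)$, and each $\chi^y_1$ factors through $\mu(\kappa(y))$. Fix a resolution $\cY$ with simple normal crossing closed fibre $E$. We treat the $p$-primary and the prime-to-$p$ part of $\chi$ separately.

The $p$-primary part is zero if $\ch F=p$. Otherwise choose $E^\circ$ away from the non-exceptional components of $\operatorname{div}(p)$. On a good curve over any \'etale extension of $B$, the valuation of $p$ is the multiplicity of $p$ along a component of $E$. So the $p$-power roots of unity on such curves have bounded order. Apply Lemma \ref{lem:move} over the $\Z_\ell$-extension of the residue field, with $\ell\ne p$. Every element of $G_1(B)$ has an $\ell$-power multiple which is a sum of norms from good curves. Thus the $p$-primary part has finite order.

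Now let $\chi$ take values of order prime to $p$. Then $\chi_1^y$ is the tame symbol followed by a character $\theta_y$ of $k_y^\times$, where $k_y$ is the residue field of $\kappa(y)$. We claim that $\theta_y=\theta_x\circ N_{k_y/\kappa(x)}$ for a character $\theta_x$ depending only on the closed point $x$ of $y$ in $\cY$. Compare $y$ with a regular curve through $x$, and pass to the \'etale extension with residue field $k_y$. It is then enough to show that $\theta_y(u)$ depends only on $x$, for $u$ in the residue field $k_B$ of $B$ and $k_y=k_B$.

Lift $u$ to a root of unity and put $\nu:=\chi(\{u,-\})$. This is a collection of weight two and of finite order prime to $p$. It is unramified, and $\nu^y_1$ is $\theta_y(u)$ times the valuation of $\kappa(y)$. Extend it by Lemma \ref{lem:blow}. At a regular point $x'$ of $E$, on a component $C$, use the symbols $\{u',t'\}$ with $u'$ a unit and $t'=0$ transversal to $C$. They show that $\nu_{x',C}$ is unramified. The relation along $C$ and weak approximation on $C$ give the same at the crossings. Proposition \ref{prop:gersten} at $x$ now proves the claim.

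Let $C$ be a component of $E$. Any $\xi\in K_2(\kappa(C))$ is the residue of an element of $K_3(F)$ with no residue along the other components. By reciprocity, $\sum_{x\in C}\theta_x(\partial_x\xi)=0$. By Moore's theorem \cite{Moore}, the cokernel of $K_2(\kappa(C))\to\bigoplus_x\kappa(x)^\times$ is the multiplicative group of the constant field of $C$. So the $\theta_x$ have bounded order.

\smallskip\noindent\textbf{Step 3: $d\ge3$.} Choose a regular principal open set $V\subset Y$, not containing $s$, on which $\chi$ is unramified and, if $\ch F=0$, $p$ is invertible. Let $T$ be its reduced complement. For $w\in V^1$ the induction hypothesis applies to $\chi^w_1$. In particular all its members have the same finite order $m_w$.

Suppose $w$ and $w'$ meet at $x\in V^2$, and let $\delta$ be a chain ending at $x$. By Proposition \ref{prop:gersten} for $B_\delta$, the members of $\chi_1^w$ and $\chi_1^{w'}$ over $\delta$ come from one character of $K_{d-1}(\kappa(x)_\delta)$ through the residue maps. These maps are surjective modulo every integer, and surjective for regular branches. Hence $m_w=m_{w'}$. In case (ii) the characters of $\mu_m$ attached to $w$ and $w'$ also agree. By Lemma \ref{lem:restrict}(4), it remains to link any two $w,w'\in V^1$ by a sequence of such pairs.

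Choose a non-unit $g\in B$ avoiding the generic points of $T$ and the points of $Y^2$ that lie in $\operatorname{Sing}Y$, $\operatorname{Sing}T$, $T\cap\bar w$ or $T\cap\bar w'$. This is possible as $d\ge3$. At each of the finitely many points $x\in Y^2$ of $V(g)\cap T$, the ideal of $T$ is not contained in $\m_x^2$. By prime avoidance we can add to $g$ an element of this ideal so that $V(g)$ is regular at all of them; this does not change $V(g)\cap T$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} for the domain $\widehat B$, the components of $V(g)$ are linked through points of $Y^2$. These points lie in $V$ by construction. Finally, $V(g)$ meets each of $\bar w$ and $\bar w'$ in a point of $V^2$.
\end{proof}

Let $B$ be normal, $d\ge2$, and let $\chi$ be a family of weight $d$ killed by $m$. A \emph{polar part} of $\chi$ at $y\in Y^1$ is a class $\psi_y\in H^1(F_y,\Z/m)$ with $\chi_P=\Psi(\psi_y)_P$ on $U^0$ for all $P$ through $y$. By (F2) it is unique up to unramified classes.

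\begin{cor}\label{cor:tame}
If $m$ is invertible in $\kappa(y)$, then $\chi$ has a polar part at $y$.
\end{cor}
\begin{proof}
The family kills $U^1$ at $y$. Let $\theta$ be the character attached to $\chi^y_0$ by Proposition \ref{prop:moore}. Compose the Kummer class of a prime element with $\pm\theta$.
\end{proof}

\section{Key results on wild ramification}\label{sec5}
In this section $A$ is any complete normal local domain of dimension $n\ge2$ with finite residue field of characteristic $p$. Polar parts $(\psi_y)$ \emph{glue} at a point $z\in X^2$ if there is $\psi\in H^1(K^\sh_z,\Z/m)$ such that $\psi-\psi_y$ is unramified at every height one prime of $A_z^\sh$.

\begin{prop}\label{prop:p}
A family of weight $n$ killed by $p$ has a polar part at every $y\in X^1$. These glue at every regular point $z\in X^2$ of residue characteristic $p$.
\end{prop}

Before proving this, we deduce its extension to higher order.

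\begin{cor}\label{cor:pr}
The same holds for a family $\chi$ killed by $m=p^r$, provided that $p\chi=\Psi(\phi)$ for some $\phi\in H^1(K,\Z/p^{r-1})$.
\end{cor}
\begin{proof}
If $\ch K=p$, then $\phi=p\tilde\phi$ in $H^1(K)$, and we apply the proposition to $\chi-\Psi(\tilde\phi)$. Let $\ch K=0$. Over any extension of $K$, the class $\phi$ is divisible by $p$ if and only if $\beta:=\phi\cup\{\zeta\}$ vanishes in the Brauer group after adjoining $\zeta$. At each flag over $K(\zeta)$, and for $b\in K_{n-1}$,
\begin{equation}\label{eq:beta}
\inv(\beta\cup b)=p\,(\chi\circ N)(\{\zeta,b\})=0.
\end{equation}

\noindent\textbf{Step 1: polar parts.} By Corollary \ref{cor:tame} we may assume $\ch\kappa(y)=p$. By Lemma \ref{lem:brauer}, $\phi=p\tilde\phi$ over a finite unramified Galois extension $M/K_y$. Choose a finite extension $K'\subset M$ of $K$, with $M=K'K_y$, over which this equation holds. Proposition \ref{prop:p} for $\chi\circ N-\Psi(\tilde\phi)$ gives a polar part $\psi'$ of $\chi\circ N$ over $M$. By uniqueness, the restriction of $\psi'$ to inertia is Galois invariant. It extends to a class $\psi_y\in H^1(K_y,\Z/m)$, because the Galois group of $K_y$ splits over that of $\kappa(y)$ \cite[II, 4.3]{Serre}. For unramified extensions, norms are surjective on $U^1$, and $U^0/U^1$ is $p$-divisible here. So $\psi_y$ is a polar part of $\chi$.

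\smallskip\noindent\textbf{Step 2: gluing.} It suffices to show that $\phi=p\tilde\phi$ over $K_z^\sh$. We can then apply Proposition \ref{prop:p} to $\chi\circ N-\Psi(\tilde\phi)$ over a finite subextension.

Take a chain $\delta$ ending at $z$. Let $R$ be the normalization of $A_\delta$ in $L:=\Frac(A_\delta)(\zeta)$, and let $\cY$ be a resolution \cite{Lipman}. We show that $\beta\in\Br(\cY)$. At a non-exceptional prime $y$, the class $\phi-p\psi_y$ is unramified, hence so is $\beta$.

Let $C$ be exceptional, and extend $\chi\circ N$ by Lemma \ref{lem:blow}. By uniqueness, $p$ times the extension is $\Psi(\phi)$, so \eqref{eq:beta} persists. Thus $\beta$ is split by a finite unramified Galois extension $M/L_C$. Write $\phi=p\tilde\phi$ over $M$. The residue field of $M$ is the function field of a regular proper curve $C'$. At the closed points $x\in C'$ we have characters $\nu_x:=\chi\circ N-\Psi(\tilde\phi)$ of $K_n(M_x)/p$, whose sum vanishes on $K_n(M)$. Using $\zeta$, embed $H^n(\kappa(C')_x)[p]$ in $K_n(M_x)/p$. On this subgroup $\nu_x=c_x\inv$ for some $c_x\in\Z/p$. The cokernel of $H^n(\kappa(C'))[p]\to\bigoplus_x\Z/p$ is $H^1(C',\Omega^{n-1}_{C'})$ modulo the image of one minus the Cartier operator. By Serre duality it is $\Z/p$. Hence $c_x$ is independent of $x$.

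For $g\in\Gal(M/L_C)$, it follows that $g\tilde\phi-\tilde\phi\in M^\times/p$ pairs trivially with these subgroups. This means that its valuation is divisible by $p$. The cocycle $g\mapsto g\tilde\phi-\tilde\phi$ represents the Hochschild--Serre image of $\beta$, and its valuation is the residue of $\beta$, up to sign. So $\beta$ is unramified along $C$, and $\beta\in\Br(\cY)$ by purity in dimension two.

The unramified Brauer group of the fraction field of a complete two-dimensional local domain with separably closed residue field vanishes \cite{CTOP}. Hence $\beta$ dies over the completion of $R^\sh$, and so over $R^\sh$ by approximation \cite{Popescu}.
\end{proof}

The proof of Proposition \ref{prop:p} will be reduced to the following case.

\begin{lem}\label{lem:snc}
Let $R$ be a two-dimensional excellent henselian regular local ring with $(n-2)$-local residue field of characteristic $p$, fraction field $L$ and parameters $t_1,t_2$. If $\ch L=0$, assume that $p$ is a unit times a monomial in $t_1,t_2$. Let $\psi_j\in H^1(L_{t_j},\Z/p)$ satisfy
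\[ \inv(\psi_1\cup\alpha)+\inv(\psi_2\cup\alpha)=0 \]
for all $\alpha\in K_n(L)$ lying in $U^0$ at every height one prime. Then there is $\psi\in H^1(R[1/t_1t_2],\Z/p)$ such that both $\psi-\psi_j$ are unramified.
\end{lem}
\begin{proof}
In characteristic zero, adjoin $(p-1)$-st roots of $t_1$, $t_2$ and of a unit. By corestriction we may thus assume $\zeta\in R$. Then $\lambda^p$ is a unit times $t_1^{e_1}t_2^{e_2}$. In characteristic $p$ put $e_j=\infty$. Let $i_j\ge0$ be minimal such that $\psi_j$ kills $U^{i_j+1}$; then $i_j\le e_j$. By reciprocity we may subtract classes of $H^1(R[1/t_1t_2],\Z/p)$ from the pair. We show that if $i_1\ge1$, this can lower $i_1$ without raising $i_2$.

Let $(i_1,\rho)$ be the leading term of $\psi_1$. Put $O=R/t_1$ and $F_1=\Frac O$. Let $W_O$ be the $O$-span of $\dlog t_1$, $\dlog t_2$ and the $\dlog$ of units. Test with $\{1+at_1^{i_1}t_2^{i_2+1},b\}$, where $a\in R$ and $b_j\in R^\times\cup\{t_1,t_2\}$. The class $\psi_2$ kills these symbols, so $\res(\bar at_2^{i_2+1}\rho\wedge\dlog b)=0$. Therefore $\rho\in t_2^{-i_2}W_O$.

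If $i_1<e_1$, then $\rho=d_{-i_1}c$, and we can take $c\in t_2^{-i_2}O$. For $p\nmid i_1$, look at the coefficient of $\dlog t_1$. For $p\mid i_1$, any term of $c$ of leading order below $-i_2$ is closed modulo higher terms, and can be removed by subtracting a $p$-th power. Subtract $\langle\tilde ct_1^{-i_1}\rangle$, where $\tilde c\in t_2^{-i_2}R$ lifts $c$.

If $i_1=e_1$, then $\psi_1$ is the Kummer class of some $u$ with $\dlog u\in t_2^lW_O$, where $l=e_2-i_2$. If $l=0$, choose $u'\in R[1/t_1t_2]^\times$ with $\dlog u'=\dlog u$. If $l>0$, the same removal of $p$-th powers gives such a $u'$ in $1+t_2^lR$. Subtract the class of $u'$. In all cases the subtracted class kills $U^{i_2+1}$ at $t_2$.

By symmetry we reach $i_1=i_2=0$. Then $\psi_j$ is unramified unless $R/t_j$ has characteristic zero. Suppose this happens for $j=2$. Then $\psi_2$ is a multiple of the Kummer class of $t_2$, up to an unramified class. Testing with $\{1+a\lambda^p,t_1,b_3,\dots,b_n\}$, with units $b_j$, shows by \eqref{eq:BK} that the multiple is zero.
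\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:p}]
Note that $H^1(K,\Z/p)\to H^1(K_y,\Z/p)$ is surjective for every discrete valuation $y$, by weak approximation and corestriction from $K(\zeta)$. We always represent polar parts by global classes.

\smallskip\noindent\textbf{Step 1: polar parts on $X$.} By Corollary \ref{cor:tame} we may assume $\ch\kappa(y)=p$. Suppose $\chi$ kills $U^{i+1}$ at $y$, with $i\ge1$. Apply Lemmas \ref{lem:restrict}(2) and \ref{lem:dual} to each member of a basis of $\Lambda^{n-1}W$. We find that all $\chi_P$ through $y$ have a common leading term $(i,\rho)$. By Lemma \ref{lem:realize} we can subtract some $\Psi(\psi)$ so that $\chi$ kills $U^i$. Finally $\chi$ kills $U^1$, and then $U^0$, since $U^0/U^1$ is $p$-divisible.

\smallskip\noindent\textbf{Step 2: gluing when $\ch K=p$.} Take a chain $\delta$ ending at $z$ and parameters $t_1,t_2$ of $A_\delta$. As $A_\delta[1/t_1]$ is a principal ideal domain, one Artin--Schreier class realizes all polar parts away from $t_1$. Subtract it and apply Lemma \ref{lem:snc}, whose hypothesis follows from \eqref{eq:R}.

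\smallskip\noindent\textbf{Step 3: polar parts on blow-ups.} Let $\ch K=0$, $Z=\overline{\{z\}}$ and $F=\kappa(z)$. Choose blow-ups at closed points $X_N\to\dots\to X_0=\Spec A_z$ such that the inverse image of $V(p)$ and of the ramification locus of $\chi$ has simple normal crossings. For each flag $\delta$ of $Z$, extend $\chi$ to $X_j\otimes A_\delta$ by Lemma \ref{lem:blow}. We show by induction on $j$ that $\chi$ has a polar part, independent of $\delta$, along each curve of $X_j$.

Let $E\simeq\mathbb P^1$ be the last exceptional curve of $X_j$. Suppose that $\chi$ kills $U^{i+1}$ along $E$, with $i\ge1$. As in Step 1, it is enough to find a common leading term $(i,\rho)$ for all $\chi_{x,E}$.

Let $\mathcal W\subset W$ be the sheaf on $E$ generated by the $\dlog$ of units and of local equations of $E$. If $t,t'$ are parameters at the centre, then $\dlog t$ and $\dlog t'$ each have one simple pole as sections of $\mathcal W$. This gives $\mathcal W\simeq\cO(-1)^2\oplus\cO^{n-2}$. Put $\cG:=\cO(-iE)|_E\otimes\Lambda^{n-1}\mathcal W$. Its summands have degree at least $-1$, so $H^1(E,\cG)=0$.

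The stalk $\cG_x$ is spanned by elements $h\dlog b$, where $h\in\cO(-iE)_x$ and the $b_l$ are invertible off $E$ near $x$. Let $a\in F_\delta$ have the lift $\tilde a\in A_\delta$. The symbol $\{1+\tilde ah,b\}$ lies in $U^0$ along every curve $y\ne E$ through $x$. Hence, summing over the points and branches above $x$ and $y$,
\begin{equation}\label{eq:key}
\chi_{x,E}(\{1+\tilde ah,b\})=-\sum_{y\ne E}\inv_{x,y}(\psi_y\cup\{1+\tilde ah,b\}).
\end{equation}
The same formula holds for local sections over $A_\delta$. So there is an effective divisor $\Delta$ on $E$, independent of $\delta$, such that each $\chi_{x,E}$ kills $\cG(-\Delta)_x$. By the relation along $E$, the sum $\sum_x\chi_{x,E}\circ\sigma_i$ defines a character $\Phi_\delta$ of $H^1(E,\cG(-\Delta))\otimes_FF_\delta$. As $H^1(E,\cG)=0$, this space is spanned by the elements $h\dlog b$ above.

We claim that, as a function of $a$, \eqref{eq:key} satisfies \eqref{eq:R} on $Z$ for some $g\cO_Z\ne0$. For gaps this is reciprocity on $Z$. For chains $Q$ of length $\dim Z-1$, we treat each of the finitely many non-zero terms $y$ separately.

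Extend $X_j$ to a normal projective $X$-scheme, and let $\Spec S$ be one of finitely many affine charts covering the closure of $x$. Let $J_y$ be a high symbolic power of $y$ in $S$. Let $J'$ be the intersection of high symbolic powers of the other height one primes at which $\psi_y$ is ramified or some $b_l$ is not a unit. Let $x'$ be a point of codimension two on $\bar y$, and let $u\equiv1\bmod J_y+J'$ be a unit in a henselian ind-\'etale local ring at $x'$. Then
\begin{equation}\label{eq:van}
\partial_{x'}\partial_y(\psi_y\cup\{u,b\})=0.
\end{equation}
Indeed, $u$ is a product of units in $1+J_y$ and $1+J'$. The first has no residue along $y$. The second has none along the other primes, and we use reciprocity at $x'$.

By \eqref{eq:van} we may change $h$ modulo a high power of $\m_x$. The ring $\cO_x/\m_x^M$ is the localization of the image of $S$ at $A-z$. Hence, after multiplying $h$ by some $g\in A-z$ and making such a change, we may assume the following: $h\in S$ vanishes at $x$, and lies in $J_y+J'$ at all the other $x'$. Now let $\tilde a\in A_Q$, and let $w$ be one of the finitely many closed points of $\bar x\otimes A_Q$ in the chart. Then $1+\tilde ah$ is a unit at $w$. By \eqref{eq:van}, the class $\partial_y(\psi_y\cup\{1+\tilde ah,b\})$ has residues near $w$ only at points over $x$. Reciprocity at $w$ shows that their invariants add up to zero. Taking the product of the elements $g$ over all charts and all $y$ proves the claim.

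By Lemma \ref{lem:dual}, there is an $F$-linear map $\Phi:H^1(E,\cG(-\Delta))\to\Omega_F^{n-2}$ with $\Phi_\delta=\res_\delta\circ\Phi$ for all $\delta$. By Serre duality, $\Phi$ is the sum of the residues of a map $\cG(-\Delta)\to\Omega^{n-1}_E$. At the generic point this map is multiplication by some $\rho\in W$, which is the required leading form.

\smallskip\noindent\textbf{Step 4: gluing when $\ch K=0$.} By Lemma \ref{lem:snc}, the polar parts glue at every closed point of $X_N$. On $X':=X_N\otimes A_z^\sh$ they therefore form a cycle in the complex
\[ H^1(K_z^\sh,\Z/p)\to\bigoplus_yH^2_y(X',\Z/p)\to\bigoplus_xH^3_x(X',\Z/p). \]
Its middle homology is a subquotient of $H^2(X',\Z/p)$. This group vanishes by proper base change, since the closed fibre is a proper curve over a separably closed field of characteristic $p$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec6}
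Let $A$ be regular again. The case $n=1$ is local class field theory, so we assume $n\ge2$.

\begin{proof}[Proof of $(3)$]
If $\Psi(\psi)=0$, then $\psi$ is unramified in codimension one. By Zariski--Nagata purity it comes from $k$. By Corollary \ref{cor:unr}, $\Psi$ identifies $H^1(k,\Z/m)$ with $\Hom(C_0,\Z/m)$. So $\Psi$ is injective.

For surjectivity we may assume that $m$ is a prime power. Let $\chi$ be a character of $C_{ND}$ killed by $m$. If $p\nmid m$, it has polar parts by Corollary \ref{cor:tame}. If $m=p^r$, then $p\chi=\Psi(\phi)$ by induction on $r$, and Corollary \ref{cor:pr} applies. The polar parts define an element of $E_1^{1,1}$ in the coniveau spectral sequence
\[ E_1^{a,b}=\bigoplus_{x\in X^a}H^{a+b}_x(X,\Z/m)\Longrightarrow H^{a+b}(X,\Z/m). \]
By \cite[Theorem 1.1.1]{CS}, for a regular local ring of dimension $a\ge1$, cohomology with coefficients in $\Z/m$ and support in the closed point vanishes in degrees $\le a$. Hence, for $z\in X^2$, the group $H^3_z(X,\Z/m)$ injects into the corresponding group for $A_z^\sh$. It is zero if $m$ is invertible at $z$, by absolute purity \cite[XVI]{ILO}. So our element is a $d_1$-cycle, because the polar parts glue. The higher differentials take values in groups $H^3_x$ with $x$ of codimension at least three, and these vanish. Since $H^2(X,\Z/m)=H^2(k,\Z/m)=0$, the element comes from some $\psi\in H^1(K,\Z/m)$.

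Now $\chi-\Psi(\psi)$ is unramified, so it factors through $C_0$ and comes from $H^1(k,\Z/m)$. Finally, $\psi$ is unramified on $U$ by (F2) and purity.
\end{proof}

\begin{proof}[Proof of $(1)$]
Let $\chi$ be any character of $C_D$, not necessarily of finite order. By Lemma \ref{lem:cont} it kills $U^N$ at the components $y$ of $D$, with $N$ depending only on $D$. If $\ch\kappa(y)=p$, then $p^N$ kills $U^1/U^N$. If $\ch\kappa(y)=0$, then $\chi$ kills $U^1$ by Lemma \ref{lem:restrict}(3). So $p^N\chi$ kills $U^1$ everywhere. By Proposition \ref{prop:moore}, the family $(p^N\chi)^y_0$ is killed by $|\mu(\kappa(y))|$. Put $M:=p^N\prod_y|\mu(\kappa(y))|$. Then $M\chi$ is unramified, and factors through $C_0=\Z$. Hence $MC_D^0=0$.

If $D$ is reduced, $\chi$ itself kills $U^1$. Then $\chi\mapsto(\chi^y_0)_y$ embeds the dual of $C_D^0$ in the dual of the finite group $\bigoplus_y\mu(\kappa(y))$. For any $D$, the same map embeds the dual of the prime-to-$p$ part of $C^0_D$ in the dual of $\bigoplus_yk_y^\times$. This last embedding is onto, since the proof of (3) realizes arbitrary polar parts of order prime to $p$.
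\end{proof}

\begin{proof}[Proof of $(2)$]
The image is dense because $\Psi$ is injective and each $C_U\to C_{ND}$ is surjective. By (1), the characters of finite order separate the points of $C_{ND}$. So injectivity follows from (3) when $A$ is complete.

In general, write $\widehat A$ as a filtered colimit of smooth $A$-algebras $B_i$ \cite{Popescu}. Each $B_i$ has sections $B_i\to A$ which are arbitrarily close to the given map to $\widehat A$. The sheaves $\cK_n(\cO,\mathcal I_D)$ are functorial, and their cohomology with supports in $V(\m)$ commutes with this colimit. Pulling back along sections shows that $C_D(A)\to C_D(\widehat A)$ is injective for all $D$.

Let $0\ne c\in C_U$. By the complete case, some $\hat\psi\in H^1(\widehat U,\Z/m)$ is non-zero on the image of $c$. It descends to $B_i\otimes_AU$ for some $i$, and each section $\sigma$ gives a class $\psi_\sigma\in H^1(U,\Z/m)$. There is one $N$ such that $\hat\psi$ and all $\psi_\sigma$ factor through the class groups of modulus $ND$. If $m$ is invertible in $K$, this holds because deep units are $m$-th powers. For the $p$-part in characteristic $p$, it holds because the $\psi_\sigma$ are given by Witt vectors with poles of bounded order \cite{K4}.

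By Lemma \ref{lem:restrict}(4) and Corollary \ref{cor:unr}, the image of $c$ in $C_{ND}$ is a finite sum of classes of elements $a_j\in\kappa(x_j)^\times$, with $x_j$ one-dimensional points of $X$ lying in $U$. The same $a_j$, viewed in the completed fields, represent its image over $\widehat A$. We have
\[ \psi_\sigma(\rho_U(c))=\sum_j\inv(\psi_\sigma|_{x_j}\cup a_j), \]
and likewise for $\hat\psi$. The fibre of a finite \'etale torsor over a point with values in a local field is locally constant, up to isomorphism, in the valuation topology. So, for $\sigma$ close enough, $\psi_\sigma$ and $\hat\psi$ have the same restriction to the completion of each $\kappa(x_j)$. Therefore $\psi_\sigma(\rho_U(c))\ne0$.
\end{proof}

\end{document}
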